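\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\R}{\mathbb{R}}

\title[A Hahn--Banach theorem for Hilbert couples]
{A Hahn--Banach theorem for Hilbert couples\\ and interpolation of subspaces and quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a linear mapping from an arbitrary subspace of a Hilbert couple into another Hilbert couple extends to a contraction of couples if and only if it does not increase the quadratic $K$-functional. Hence interpolation with function parameters commutes with passage to a subspace or a quotient exactly when there is a common projection or right inverse. We also treat each number parameter separately and obtain a necessary and sufficient condition in the Lions--Magenes problem on interpolation of subspaces. For every open set and every couple of Sobolev inner product spaces over it, the interpolation Hilbert spaces are H\"ormander spaces if and only if the couple has a common extension operator. One of our examples is a linear solution operator for $\overline\partial$ that is bounded in all Sobolev norms of nonnegative order, on any smoothly bounded pseudoconvex domain.
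\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Over $\R^n$, interpolation between Sobolev inner product spaces is computed with the Fourier transform. The spaces that occur in boundary-value problems, however, are subspaces and quotients of these spaces. They are usually handled by the retraction principle \cite[Sec.~1.2.4, 1.17]{Triebel}: interpolation formulas pass to a subspace if one projection onto it is bounded in both norms, and to a quotient if one right inverse of the quotient mapping is bounded in both norms. In this way V.~A.~Mikhailets and A.~A.~Murach \cite{MM} deduced from V.~I.~Ovchinnikov's theorem \cite{Ovch} that the interpolation Hilbert spaces between Sobolev spaces over a bounded Lipschitz domain are H\"ormander spaces. Their right inverse is the extension operator of V.~S.~Rychkov \cite{Rychkov}.

Without such an operator the formulas may fail. J.-L.~Lions and E.~Magenes \cite[Chap.~1, Problem~18.5]{LM} asked for criteria under which interpolation of closed subspaces gives a closed subspace. The problem has been solved for subspaces of codimension one \cite{IK} and of finite codimension \cite{AKM}. There is also a criterion for the result to be the whole interpolation space \cite{ACK}. For general subspaces, $K$-closedness in the sense of G.~Pisier \cite{Pisier} and S.~Janson \cite{Janson} is a sufficient condition. As to quotients, S.~N.~Chandler-Wilde, D.~P.~Hewett, and A.~Moiola \cite{CHM} found open sets over which Sobolev spaces do not form an interpolation scale. They asked for which ranges of orders these spaces do form one. They also conjectured that the scale is never exact over a proper open subset of $\R^n$.

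Our purpose is to prove that, for Hilbert spaces, the retraction principle has a converse. No assumption is made on the codimension of the subspace or on the geometry of the open set. The converse rests on an extension theorem of Hahn--Banach type for operators between Hilbert couples, which holds with constant one. In its dual form it says the following. If a linear equation can be solved, for each right-hand side separately, with two Hilbert norm estimates at once, then it can be solved by a linear operator with the same two estimates.

For a one-dimensional subspace the extension theorem is due to Y.~Ameur \cite{Ameur} and, with a larger constant, to A.~A.~Sedaev \cite{Sedaev}. That case already implies the theorems of Donoghue and L\"owner \cite{Ameur}. Analogous results are known for nest algebras \cite{Arveson,KMT}. Our proof does not use these works. It combines duality with a simultaneous change of two tensor representations. A device of the latter kind was used in operator space theory by T.~Oikhberg, G.~Pisier, and D.~Shlyakhtenko \cite{OP,PS}.

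The paper has six sections. In Section~\ref{sec2} we state the extension theorem and its consequences for subspaces, quotients, and Sobolev spaces. Section~\ref{sec3} collects auxiliary facts, and Section~\ref{sec4} contains the proofs. In Section~\ref{sec5} we turn to number parameters. There we construct a single projection or right inverse for a whole scale, give the criterion in the Lions--Magenes problem, and prove the conjecture from \cite{CHM}. Section~\ref{sec6} presents two applications and two examples that mark the limits of the theorems.

\section{Hilbert couples and the main results}\label{sec2}

All linear spaces are complex. A Hilbert couple $X=[X_0,X_1]$ consists of two Hilbert spaces embedded continuously in a Hausdorff topological vector space. For $t>0$ we put
\begin{align*}
K(t,x;X)&:=\inf_{x=x_0+x_1}\bigl(\|x_0\|_{X_0}^2+t^2\|x_1\|_{X_1}^2\bigr)^{1/2},&&x\in X_0+X_1,\\
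J(t,x;X)&:=\bigl(\|x\|_{X_0}^2+t^2\|x\|_{X_1}^2\bigr)^{1/2},&&x\in X_0\cap X_1.
\end{align*}
An operator $T:X\to Y$ between couples is a linear mapping $X_0+X_1\to Y_0+Y_1$ that is bounded from $X_j$ to $Y_j$ for $j\in\{0,1\}$. The larger of these two norms is denoted by $\|T\|$.

\begin{theorem}\label{thHB}
Let $X$ and $Y$ be Hilbert couples, let $E$ be any linear subspace of $X_0+X_1$, and let $T:E\to Y_0+Y_1$ be a linear mapping. Then $T$ extends to an operator $\widetilde T:X\to Y$ with $\|\widetilde T\|\leq1$ if and only if
\begin{equation}\label{eqHB}
K(t,Tx;Y)\leq K(t,x;X)\quad\text{for all}\quad x\in E,\ t>0.
\end{equation}
\end{theorem}

We call a Hilbert couple $X$ admissible if its spaces are separable and $X_1$ is embedded continuously and densely in $X_0$. Such a couple has a generating operator $A$. This is the positive definite self-adjoint operator in $X_0$ with domain $X_1$ and $\|Ax\|_{X_0}=\|x\|_{X_1}$.

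Let $\Psi$ be the class of functions $\psi:(0,\infty)\to(0,\infty)$ such that $\psi(\lambda)$ and $\lambda/\psi(\lambda)$ are both nondecreasing. For $\psi\in\Psi$, the space $X_\psi=[X_0,X_1]_\psi$ is the domain of $\psi(A)$ with the norm $\|\psi(A)x\|_{X_0}$. We write $X_\theta$ if $\psi(\lambda)=\lambda^\theta$, $0\leq\theta\leq1$. Up to equivalence near $+\infty$, the class $\Psi$ consists of all interpolation parameters \cite[Propositions 3.1, 3.3]{MM}.

A subcouple of an admissible couple $X$ is a couple $N=[N_0,N_1]$ such that $N_j$ is a closed subspace of $X_j$, with the induced norm, and $N_1$ is a dense subset of $N_0$. The density is only a normalization, since one can replace $N_0$ with the closure of $N_1$.

\begin{theorem}\label{thSub}
For a subcouple $N$ of an admissible couple $X$, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $N_\psi$ is closed in $X_\psi$ for every $\psi\in\Psi$;
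\item[(ii)] there is $c>0$ such that $K(t,x;N)\leq c\,K(t,x;X)$ for all $x\in N_0$ and $t>0$;
\item[(iii)] there are $c>0$ and an operator $P:X\to N$ such that $\|P\|\leq c$ and $P=\Id$ on $N_0$.
\end{enumerate}
Conditions \textup{(ii)} and \textup{(iii)} hold with the same numbers $c$.
\end{theorem}

Thus a subcouple is $K$-closed if and only if it is complemented.

\begin{theorem}\label{thQuot}
For an operator $R:X\to Y$ between admissible couples, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $R(X_\psi)=Y_\psi$ for every $\psi\in\Psi$;
\item[(ii)] there is $c>0$ such that, for each $y\in Y_1$ and $t>0$, the equation $Rx=y$ has a solution $x\in X_1$ with $J(t,x;X)\leq c\,J(t,y;Y)$;
\item[(iii)] there is $c>0$ such that, for each $y\in Y_1$, this equation has a solution $x\in X_1$ with $\|x\|_{X_j}\leq c\,\|y\|_{Y_j}$ for both $j\in\{0,1\}$;
\item[(iv)] there are $c>0$ and an operator $S:Y\to X$ such that $\|S\|\leq c$ and $RS=\Id$.
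\end{enumerate}
Conditions \textup{(ii)--(iv)} hold with the same numbers $c$.
\end{theorem}

\begin{remark}
Function parameters are essential here. Power functions do not suffice, even if the constants are uniform in $\theta\in[0,1]$; see Example~\ref{exTreil}.
\end{remark}

Let us pass to function spaces. Given real numbers $s_0<s_1$, we denote by $\mathrm{OR}(s_0,s_1)$ the class of Borel functions $\varphi:[1,\infty)\to(0,\infty)$ that satisfy, for some $c\geq1$,
\[
c^{-1}\lambda^{s_0}\leq\varphi(\lambda t)/\varphi(t)\leq c\,\lambda^{s_1}\quad\text{for all}\quad t,\lambda\geq1.
\]
The union of these classes is $\mathrm{OR}$. For $\varphi\in\mathrm{OR}$, the H\"ormander space $H^\varphi(\R^n)$ has the norm $\|\varphi(\langle\xi\rangle)\widehat u\|_{L_2}$, where $\langle\xi\rangle:=(1+|\xi|^2)^{1/2}$ and the Fourier transform is unitary. If $\Omega\subseteq\R^n$ is open, then $H^\varphi(\Omega)$ is the space of restrictions to $\Omega$, with the quotient norm. The choice $\varphi(t)=t^s$ gives the Sobolev space $H^{(s)}(\Omega)$.

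A space intermediate for a couple $Y$ is an interpolation space if every operator $Y\to Y$ is bounded on it. Equalities of spaces are understood up to equivalence of norms unless we say otherwise.

\begin{theorem}\label{thSob}
Let $\Omega\subseteq\R^n$ be an arbitrary nonempty open set, let $s_0<s_1$, and let $Y:=[H^{(s_0)}(\Omega),H^{(s_1)}(\Omega)]$. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] every interpolation Hilbert space for $Y$ equals $H^\varphi(\Omega)$ for some $\varphi\in\mathrm{OR}$;
\item[(ii)] every space $H^\varphi(\Omega)$ with $\varphi\in\mathrm{OR}(s_0,s_1)$ is an interpolation space for $Y$;
\item[(iii)] $Y_\psi=H^{\varphi_\psi}(\Omega)$ for every $\psi\in\Psi$, where $\varphi_\psi(t):=t^{s_0}\psi(t^{s_1-s_0})$;
\item[(iv)] there is $c>0$ such that each $u\in H^{(s_1)}(\Omega)$ has an extension $U$ with
\[
\|U\|_{H^{(s_j)}(\R^n)}\leq c\,\|u\|_{H^{(s_j)}(\Omega)}\quad\text{for both}\quad j\in\{0,1\};
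\]
\item[(v)] one linear extension operator is bounded from $H^{(s_j)}(\Omega)$ to $H^{(s_j)}(\R^n)$ for both $j\in\{0,1\}$.
\end{enumerate}
The least possible norm of the operator in \textup{(v)} equals the least $c$ in \textup{(iv)}.
\end{theorem}

\begin{remark}
Conditions (i) and (ii) correspond to the two halves of the main theorem of \cite{MM}, and the argument given there derives them from (v). Theorem~\ref{thSob} shows that either half implies (v).
\end{remark}

\section{Auxiliary abstract results}\label{sec3}

An operator $T:X\to Y$ between admissible couples is bounded from $X_\psi$ to $Y_\psi$ for each $\psi\in\Psi$ \cite[Proposition 3.1]{MM}. By the spectral theorem we may represent $X_0$ as $L_2(d\mu)$ and $A$ as multiplication by a function $\lambda$. Then $X_\psi=L_2(\psi^2(\lambda)\,d\mu)$, and the next standard formulas are read off directly.

\begin{proposition}\label{prDual}
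Let $X$ be admissible. Then
\begin{gather}
K(t,x;X)=\|tA(1+t^2A^2)^{-1/2}x\|_{X_0},\label{eqK}\\
\|x\|_{X_\theta}^2=c_\theta\int_0^\infty t^{-2\theta-1}K(t,x;X)^2\,dt,\quad 0<\theta<1,\label{eqTheta}
\end{gather}
where $c_\theta$ depends only on $\theta$. The dual couple $X':=[X_1^*,X_0^*]$ is admissible. We have $(X_\psi)^*=X'_{\psi'}$ with $\psi'(\lambda):=\lambda/\psi(\lambda)$, and
\begin{equation}\label{eqKJ}
K(t,f;X')=t\sup_{0\neq x\in X_1}\frac{|f(x)|}{J(t,x;X)}.
\end{equation}
\end{proposition}

We also need three published results. The first is Ovchinnikov's theorem \cite[Theorem 11.4.1]{Ovch}, in the form given in \cite[Proposition 3.2]{MM}.

\begin{proposition}\label{prOvch}
The interpolation Hilbert spaces for an admissible couple $X$ are exactly the spaces $X_\psi$ with $\psi\in\Psi$.
\end{proposition}

The second is \cite[Theorems 4.1, 4.2, and Proposition 3.5]{MM}.

\begin{proposition}\label{prMM}
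If $X=[H^{(s_0)}(\R^n),H^{(s_1)}(\R^n)]$, then $X_\psi=H^{\varphi_\psi}(\R^n)$ with equality of norms. Up to equivalence, the functions $\varphi_\psi$ with $\psi\in\Psi$ are exactly the members of $\mathrm{OR}(s_0,s_1)$. For each $\varphi\in\mathrm{OR}$ there are $c$ and $\ell$ such that
\begin{equation}\label{eqWeight}
\varphi(\langle\xi\rangle)\leq c\,(1+|\xi-\eta|)^\ell\,\varphi(\langle\eta\rangle)\quad\text{for all}\quad\xi,\eta\in\R^n.
\end{equation}
\end{proposition}

The third is due to G.~R.~Allan \cite{Allan}; see also \cite{Shubin}. It is used only in Sections \ref{sec5} and \ref{sec6}.

\begin{proposition}\label{prAllan}
Let $\Phi$ be a holomorphic function on a domain in $\mathbb C$ whose values are bounded operators between two Hilbert spaces. If every $\Phi(z)$ has a bounded right \textup{(}left\textup{)} inverse, then a right \textup{(}left\textup{)} inverse can be chosen to depend holomorphically on $z$.
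\end{proposition}

We now prove the algebraic fact behind Theorem~\ref{thHB}. It allows us to write two tensors over one linearly independent system at no cost.

\begin{proposition}\label{prTensor}
Let $X_0$ and $X_1$ be Hilbert spaces. Let $F$ be a linear space with seminorms $|\cdot|_0$ and $|\cdot|_1$ induced by nonnegative Hermitian forms. Consider finite sums
\[
w_j=\sum_k x_{j,k}\otimes g_{j,k}\in X_j\otimes F,\quad j\in\{0,1\}.
\]
Then there are linearly independent $f_1,\dots,f_m\in F$ and vectors $u_{j,i}\in X_j$ such that, for both $j\in\{0,1\}$, we have $w_j=\sum_i u_{j,i}\otimes f_i$ and
\begin{equation}\label{eqTensor}
\sum_i\|u_{j,i}\|_{X_j}|f_i|_j\leq\Bigl(\sum_k\|x_{j,k}\|_{X_j}^2\Bigr)^{1/2}\Bigl(\sum_k|g_{j,k}|_j^2\Bigr)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Let $G$ be the linear span of all the $g_{j,k}$. On its dual space $G^*$ consider the nonnegative Hermitian forms
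\[
q_j(\xi,\eta):=\sum_k\xi(g_{j,k})\,\overline{\eta(g_{j,k})},\quad j\in\{0,1\}.
\]
The form $q_0+q_1$ is positive definite. Diagonalizing $q_0$ with respect to it, we obtain a basis $\xi_1,\dots,\xi_m$ of $G^*$ that is orthogonal for both $q_0$ and $q_1$. Let $f_1,\dots,f_m$ be the dual basis of $G$. Then $g_{j,k}=\sum_i\xi_i(g_{j,k})f_i$, and so
\[
w_j=\sum_iu_{j,i}\otimes f_i\quad\text{with}\quad u_{j,i}:=\sum_k\xi_i(g_{j,k})\,x_{j,k}.
\]

Fix $j$. The numerical vectors $(\xi_i(g_{j,k}))_k$, $i=1,\dots,m$, are pairwise orthogonal. Denote their lengths by $\alpha_i$. Expanding $|g_{j,k}|_j^2$ and summing over $k$, we get
\[
\sum_k|g_{j,k}|_j^2=\sum_i\alpha_i^2\,|f_i|_j^2.
\]
Bessel's inequality, applied to each coordinate in an orthonormal basis of $X_j$, gives
\[
\sum_{i:\,\alpha_i>0}\alpha_i^{-2}\|u_{j,i}\|_{X_j}^2\leq\sum_k\|x_{j,k}\|_{X_j}^2.
\]
Finally, $u_{j,i}=0$ if $\alpha_i=0$. Now \eqref{eqTensor} follows from the Cauchy--Schwarz inequality.
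\end{proof}

\section{Proof of the main results}\label{sec4}

\begin{proof}[Proof of Theorem~\ref{thHB}]
\textsl{Necessity.} Apply $\widetilde T$ to a decomposition $x=x_0+x_1$ and take the infimum.

\textsl{Sufficiency.} Let $F$ be the dual of the Banach space $Y_0+Y_1$. For $f\in F$, let $|f|_j$ be the norm of the restriction of $f$ to $Y_j$. Since $Y_j^*$ is a Hilbert space, this seminorm is induced by a nonnegative Hermitian form.

Suppose that $x=u_0+u_1\in E$ with $u_j\in X_j$, and let $f\in F$. By the Cauchy--Schwarz inequality and \eqref{eqHB},
\begin{align*}
|f(Tx)|^2&\leq K(t,Tx;Y)^2\,\bigl(|f|_0^2+t^{-2}|f|_1^2\bigr)\\
&\leq\bigl(\|u_0\|_{X_0}^2+t^2\|u_1\|_{X_1}^2\bigr)\bigl(|f|_0^2+t^{-2}|f|_1^2\bigr).
\end{align*}
Taking the infimum over $t>0$, we obtain
\begin{equation}\label{eqRankOne}
|f(Tx)|\leq\|u_0\|_{X_0}|f|_0+\|u_1\|_{X_1}|f|_1.
\end{equation}

On the algebraic tensor product $W:=(X_0+X_1)\otimes F$ define the seminorm
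\[
p(w):=\inf\sum_{j=0}^1\sum_k\|x_{j,k}\|_{X_j}|g_{j,k}|_j,
\]
where the infimum is taken over all finite representations
\begin{equation}\label{eqRep}
w=\sum_{j=0}^1\sum_kx_{j,k}\otimes g_{j,k},\quad x_{j,k}\in X_j,\ g_{j,k}\in F.
\end{equation}
On the subspace $E\otimes F$ define a linear functional by $\Lambda(x\otimes f):=f(Tx)$. We claim that $|\Lambda|\leq p$ there.

Let $w\in E\otimes F$ be written as in \eqref{eqRep}. By Proposition~\ref{prTensor},
\[
w=\sum_i(u_{0,i}+u_{1,i})\otimes f_i,
\]
where the $f_i$ are linearly independent and \eqref{eqTensor} holds. Choose linear functionals $\xi_i$ on $F$ with $\xi_i(f_l)=\delta_{il}$. Then $u_{0,i}+u_{1,i}=(\Id\otimes\xi_i)w\in E$. We may therefore apply \eqref{eqRankOne} to each term, which gives
\[
|\Lambda(w)|\leq\sum_{j=0}^1\sum_i\|u_{j,i}\|_{X_j}|f_i|_j
\leq\frac12\sum_{j=0}^1\sum_k\bigl(\|x_{j,k}\|_{X_j}^2+|g_{j,k}|_j^2\bigr).
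\]
This holds for every representation \eqref{eqRep}. In particular, we may replace each pair $(x_{j,k},g_{j,k})$ with $(r_{j,k}x_{j,k},\,g_{j,k}/r_{j,k})$, where $r_{j,k}>0$. The infimum of the right-hand side over these numbers is $\sum_{j,k}\|x_{j,k}\|_{X_j}|g_{j,k}|_j$. The claim follows.

By the Hahn--Banach theorem, $\Lambda$ extends to $W$ with $|\Lambda|\leq p$. If $x\in X_j$, then
\[
|\Lambda(x\otimes f)|\leq\|x\|_{X_j}|f|_j\quad\text{for all}\quad f\in F.
\]
Thus $f|_{Y_j}\mapsto\Lambda(x\otimes f)$ is a well-defined functional of norm at most $\|x\|_{X_j}$ on a subspace of $Y_j^*$. Since $Y_j$ is reflexive, there is $y\in Y_j$ such that $\|y\|_{Y_j}\leq\|x\|_{X_j}$ and $f(y)=\Lambda(x\otimes f)$ for all $f\in F$.

By additivity, for every $x\in X_0+X_1$ there is $\widetilde Tx\in Y_0+Y_1$ such that $f(\widetilde Tx)=\Lambda(x\otimes f)$ for all $f\in F$. This vector is unique because $F$ separates points. Hence $\widetilde T$ is linear, coincides with $T$ on $E$, and is a contraction from $X_j$ to $Y_j$ for each $j$.
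\end{proof}

Theorems \ref{thSub} and \ref{thQuot} will be deduced from the next result.

\begin{theorem}\label{thLeft}
For an operator $T:Y\to X$ between admissible couples, the following conditions are equivalent, with the same numbers $c>0$ in \textup{(ii)} and \textup{(iii)}:
\begin{enumerate}
\item[(i)] $T:Y_\psi\to X_\psi$ is bounded below for every $\psi\in\Psi$;
\item[(ii)] for some $c$ we have $K(t,y;Y)\leq c\,K(t,Ty;X)$ for all $y\in Y_0$ and $t>0$;
\item[(iii)] for some $c$ there is an operator $L:X\to Y$ with $LT=\Id$ and $\|L\|\leq c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (iii) implies (ii) directly and (i) by interpolation. If (ii) holds, then $T$ is injective. Applying Theorem~\ref{thHB} to the mapping $c^{-1}T^{-1}$ on $E:=T(Y_0)$, we obtain (iii).

Suppose that (i) holds and (ii) fails. In either couple write $N_t(x):=K(t,x)/t$. This norm is nonincreasing in $t$ and does not exceed the norm of the smaller space of the couple. By \eqref{eqK}, for each $\delta>0$ the norms $K(t,\cdot)$ with $t\geq\delta$ are uniformly equivalent to the norm of the larger space. Hence (i) with $\psi=1$ gives the inequality in (ii) for $t\geq\delta$, with a constant depending on $\delta$. Since (ii) fails and $Y_1$ is dense in $Y_0$, for all $\varepsilon,\delta>0$ there are $t<\delta$ and $y\in Y_1$ such that $N_t(y)=1$ and $N_t(Ty)<\varepsilon$.

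We choose $b_k$, $t_k$, and $y_k$ by induction on $k\geq1$. First take $b_k\in(0,2^{-k}]$ such that
\[
b_k\|Ty_i\|_{X_1}\leq2^{-k}b_i/i\quad\text{for all}\quad i<k.
\]
Then take $t_k<t_{k-1}$, where $t_0:=1$, and $y_k\in Y_1$ such that $N_{t_k}(y_k)=1$ and $N_{t_k}(Ty_k)<b_k/k$. The function
\[
\psi(\lambda):=\Bigl(\sum_{l\geq1}\frac{b_l^2\lambda^2}{1+t_l^2\lambda^2}\Bigr)^{1/2}
\]
belongs to $\Psi$. By \eqref{eqK}, the squared norm in $X_\psi$ or $Y_\psi$ is $\sum_lb_l^2N_{t_l}(\cdot)^2$. Therefore $\|y_k\|_{Y_\psi}\geq b_k$.

On the other hand, $b_lN_{t_l}(Ty_k)\leq2^{-l}b_k/k$ for every $l$. For $l\leq k$ this follows from $t_l\geq t_k$, and for $l>k$ from the choice of $b_l$. Thus $\|Ty_k\|_{X_\psi}\leq b_k/k$ for all $k$, which contradicts (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thSub}]
By the open mapping theorem, $N_\psi$ is closed in $X_\psi$ if and only if the embedding $N_\psi\hookrightarrow X_\psi$ is bounded below. Apply Theorem~\ref{thLeft} to the embedding $N\to X$.
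\end{proof}

\begin{proof}[Proof of Theorem~\ref{thQuot}]
The implications (iv)$\Rightarrow$(iii)$\Rightarrow$(ii) are evident and preserve $c$. Interpolating $S$, we get (iv)$\Rightarrow$(i).

Consider the adjoint $R^*:Y'\to X'$. If (i) holds, then $R^*$ is bounded below on $(Y_\psi)^*=Y'_{\psi'}$, and $\psi'$ runs over $\Psi$ together with $\psi$. If (ii) holds, then \eqref{eqKJ} gives $K(t,g;Y')\leq c\,K(t,R^*g;X')$ for all $g$ and $t$. In both cases Theorem~\ref{thLeft} provides a left inverse $L:X'\to Y'$ of $R^*$, and in the second case $\|L\|\leq c$. Then $S:=L^*$ satisfies (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thSob}]
Let $X$ be the Sobolev couple over $\R^n$ and let $R:X\to Y$ be the restriction operator. The couple $Y$ is admissible, and $R(X_\psi)=H^{\varphi_\psi}(\Omega)$ by Proposition~\ref{prMM}. Hence Theorem~\ref{thQuot} and the open mapping theorem give the equivalence of (iii), (iv), and (v), together with the assertion on constants. By Propositions \ref{prOvch} and \ref{prMM}, condition (iii) implies (i) and (ii).

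For the converse implications we first show that
\begin{equation}\label{eqRigid}
Y_\psi=H^\varphi(\Omega),\quad\psi\in\Psi,\ \varphi\in\mathrm{OR}\quad\Longrightarrow\quad\varphi\asymp\varphi_\psi\ \text{ on }[1,\infty).
\end{equation}
Take $\chi,\eta\in C_0^\infty(\Omega)$ with $\chi\neq0$ and $\eta\chi=\chi$. Put $u_\lambda(x):=\chi(x)e^{i\lambda x_1}$ for $\lambda\geq1$. Since $\widehat\chi$ decreases rapidly, \eqref{eqWeight} yields $\|u_\lambda\|_{H^\varphi(\R^n)}\asymp\varphi(\lambda)$ for every $\varphi\in\mathrm{OR}$.

By \eqref{eqWeight} and Young's inequality, multiplication by $\eta$ is bounded on $H^\varphi(\R^n)$. It is therefore bounded from $H^\varphi(\Omega)$ to $H^\varphi(\R^n)$. In particular, it is an operator $Y\to X$ and is bounded from $Y_\psi$ to $X_\psi$. Since $\eta\,Ru_\lambda=u_\lambda$, we conclude that
\[
\|Ru_\lambda\|_{H^\varphi(\Omega)}\asymp\varphi(\lambda)\quad\text{and}\quad\|Ru_\lambda\|_{Y_\psi}\asymp\varphi_\psi(\lambda).
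\]
This proves \eqref{eqRigid}.

Now fix $\psi\in\Psi$. Under (i) we have $Y_\psi=H^\varphi(\Omega)$ for some $\varphi$, and \eqref{eqRigid} gives (iii). Under (ii), Proposition~\ref{prOvch} gives $H^{\varphi_\psi}(\Omega)=Y_\omega$ for some $\omega\in\Psi$. By \eqref{eqRigid}, $\omega\asymp\psi$ on $[1,\infty)$. This interval contains the spectrum of the generating operator of $Y$. Hence $Y_\omega=Y_\psi$, and (iii) holds again.
\end{proof}

\section{Interpolation scales}\label{sec5}

Let $I\subseteq\R$ be an interval. A family of Hilbert spaces $\{X^s\mid s\in I\}$ is an interpolation scale if, whenever $a<b$ lie in $I$, the couple $[X^a,X^b]$ is admissible and
\[
[X^a,X^b]_\theta=X^{a+\theta(b-a)}\quad\text{for}\quad0<\theta<1.
\]
Given two scales, an operator over a subinterval $I'$ is a linear mapping on $\bigcup_{s\in I'}X^s$ that is bounded from $X^s$ to $Y^s$ for each $s\in I'$.

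The next theorem is close in spirit to the splitting theorems for Fr\'echet spaces in \cite{MH,PV}. It concerns each order separately and allows no loss of order. The openness in its first part is a form of Shneiberg's stability theorem \cite{Shneiberg}.

\begin{theorem}\label{thScale}
Let $R$ be an operator over $I$ between interpolation scales $\{X^s\}$ and $\{Y^s\}$.
\begin{enumerate}
\item[(i)] If $I$ is open, then the set of $s\in I$ for which $R:X^s\to Y^s$ is surjective is open. Over each component of this set, $R$ has a right inverse.
\item[(ii)] For any $I$, if $R$ has a right inverse over every compact subinterval, then it has a right inverse over $I$.
\end{enumerate}
Both assertions remain true with ``bounded below'' and ``left'' in place of ``surjective'' and ``right''.
\end{theorem}

\begin{proof}
The dual spaces form interpolation scales by Proposition~\ref{prDual}. So the last sentence follows from (i) and (ii) by taking adjoints.

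We use a sequence model of a scale over $[a,b]\subseteq I$. Let $A$ be the generating operator of $[X^a,X^b]$. For $k\in\mathbb Z$, let $H_k$ be the spectral subspace of $A^{1/(b-a)}$ for $[2^k,2^{k+1})$, with the norm $2^{-ka}\|\cdot\|_{X^a}$. For real $s$, let $\mathcal X^s$ be the space of sequences $x_k\in H_k$ with finite norm $(\sum_k4^{ks}\|x_k\|^2)^{1/2}$. Then $X^s=\mathcal X^s$ for $a\leq s\leq b$.

An operator $D$ between two such models has a block matrix $(D_{ik})$. Let $D_m$ be its $m$th diagonal, formed by the blocks with $i-k=m$. Let $\|\cdot\|_s$ denote the operator norm at order $s$. Then
\begin{equation}\label{eqDiag}
\|D_m\|_s=2^{m(s-\sigma)}\|D_m\|_\sigma\leq2^{m(s-\sigma)}\|D\|_\sigma.
\end{equation}
Suppose that $D$ is bounded at orders $a'<b'$. By \eqref{eqDiag}, the series $\sum_{m\geq0}\|D_m\|_s$ converges for all $s<b'$, and $\sum_{m<0}\|D_m\|_s$ converges for all $s>a'$. In particular, $D=\sum_mD_m$ at every order $s\in(a',b')$.

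\textsl{Proof of} (ii). We may assume that $I$ is not compact. Let $Z^s$ be the kernel of $R$ in $X^s$. If $S$ is a right inverse over a compact subinterval, then $\Id-SR$ projects onto these kernels. By the retraction principle, $\{Z^s\}$ is an interpolation scale.

Exhaust $I$ by nondegenerate compact intervals $I_k$, each lying in the interior of $I_{k+1}$ relative to $I$. If $I$ contains one of its endpoints, we include it in $I_1$. We claim that every operator $D$ from $\{Y^s\}$ to $\{Z^s\}$ over $I_{k+1}$ is the limit, in norm at each order $s\in I_k$, of a sequence of operators over $I_{k+2}$.

To see this, use the models of these two scales over $I_{k+2}$. If $I$ is open, take the sums $\sum_{|m|\leq l}D_m$. If $I$ contains its left endpoint $a$, take $D-\sum_{m>l}D_m$. This operator is bounded, and tends to $D$ as $l\to\infty$, at every order $s\in[a,\max I_{k+1})$. At orders $s>a$ it coincides with $\sum_{m\leq l}D_m$, and so it is bounded at all of them. The case of a right endpoint is symmetric. The claim is proved.

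We now construct right inverses $S_k$ over $I_{k+1}$, starting with an arbitrary $S_1$. Given $S_k$, take any right inverse $S'$ over $I_{k+2}$. The difference $D:=S_k-S'$ takes values in the kernel scale. Approximate it by an operator $\widetilde D$ as in the claim, and set $S_{k+1}:=S'+\widetilde D$. This is a right inverse over $I_{k+2}$. We can make the norm of $S_{k+1}-S_k:Y^s\to X^s$ less than $2^{-k}$ whenever $s$ is an endpoint of one of $I_1,\dots,I_k$. Then $S_k$ converges at the endpoints of every $I_l$ and, by interpolation, at every order $s\in I$. The limit is the required right inverse.

\textsl{Proof of} (i). Use the models over an interval $[a,b]\subset I$. By \eqref{eqDiag}, the function
\[
\Phi(z):=\sum_mz^mR_m:\ \mathcal X^0\to\mathcal Y^0
\]
is holomorphic for $2^a<|z|<2^b$. If $|z|=2^s$, then $U_z:(x_k)\mapsto(z^kx_k)$ maps order $s$ isometrically onto order $0$ in each model, and $\Phi(z)=U_zRU_z^{-1}$. Hence $\Phi(z)$ is surjective exactly when $R:X^s\to Y^s$ is. Surjective operators form an open set, so the first assertion follows.

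Suppose that $R$ is surjective at all orders in $(a,b)$. By Proposition~\ref{prAllan}, $\Phi$ has a holomorphic right inverse $\sum_mz^mG^{(m)}$ on the annulus. Comparing Laurent coefficients, we get $\sum_mR_{l-m}G^{(m)}=\delta_{l0}\,\Id$. Let $B_m$ be the $m$th diagonal of $G^{(m)}$. The $l$th diagonal of the last identity is
\[
\sum_mR_{l-m}B_m=\delta_{l0}\,\Id.
\]
Moreover, $\sum_m\|B_m\|_s\leq\sum_m2^{ms}\|G^{(m)}\|_0<\infty$ for $a<s<b$. Summing over $l$, we see that $\sum_mB_m$ is a right inverse of $R$ over $(a,b)$. Thus $R$ has a right inverse over every compact subinterval of a component, and it remains to apply (ii).
\end{proof}

We can now answer the question of Lions and Magenes for each value of the parameter.

\begin{theorem}\label{thLM}
Let $N$ be a subcouple of an admissible couple $X$, and let $0<\theta<1$. The following conditions are equivalent:
\begin{enumerate}
\item[(i)] $N_\theta$ is closed in $X_\theta$;
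\item[(ii)] there are $c,\varepsilon>0$ such that, for all $x\in N_0\cap N_1$ and $t>0$,
\[
t^{-\theta}K(t,x;N)\leq c\,\sup_{\tau>0}\,\min\Bigl\{\frac t\tau,\frac\tau t\Bigr\}^{\varepsilon}\,\tau^{-\theta}K(\tau,x;X);
\]
\item[(iii)] one linear mapping is a bounded projection of $X_\sigma$ onto $N_\sigma$ for all $\sigma$ near $\theta$.
\end{enumerate}
The set of such $\theta$ is open, and a single projection serves each of its components.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thScale}(i) to the embedding of $\{N_\sigma\}$ in $\{X_\sigma\}$ over $(0,1)$. This gives (i)$\Leftrightarrow$(iii) and the last assertion.

For (i)$\Leftrightarrow$(ii) we use a commutator estimate of the kind introduced in \cite{JRW}. Put
\[
a_k(x):=2^{-k\theta}K(2^k,x;N),\quad b_k(x):=2^{-k\theta}K(2^k,x;X),\quad k\in\mathbb Z.
\]
These are norms, and $b_k\leq a_k$. Let $\|\cdot\|$ denote the norm in $\ell_2(\mathbb Z)$. By \eqref{eqTheta}, condition (i) means that $\|a(x)\|\leq M\|b(x)\|$ on $N_\theta$ for some $M$. Condition (ii) gives $a_m\leq C\sum_k2^{-\varepsilon|k-m|}b_k$ on the dense set $N_0\cap N_1$. So it implies (i) by Young's inequality.

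Assume (i), and let $x\in N_0\cap N_1$. Write $x=u_k+v_k$, where $\|u_k\|_{N_0}$ and $2^k\|v_k\|_{N_1}$ are at most $2K(2^k,x;N)$. Put $d_k:=u_{k+1}-u_k=v_k-v_{k+1}$. Then $x=\sum_kd_k$ in $N_0+N_1$, and
\[
a_l(d_k)\leq C\,2^{-\delta|k-l|}a_k(x),\quad\text{where}\quad\delta:=\min\{\theta,1-\theta\}.
\]
Fix $m\in\mathbb Z$ and $0<\varepsilon<\delta$. Set $\omega_k:=2^{-\varepsilon|k-m|}$ and $y:=\sum_k\omega_kd_k\in N_\theta$. Since $|\omega_k-\omega_l|\leq(2^{\varepsilon|k-l|}-1)\,\omega_k$, we have
\[
e_l:=a_l(y-\omega_lx)\leq C\sum_k(2^{\varepsilon|k-l|}-1)\,2^{-\delta|k-l|}\,\omega_ka_k(x).
\]
Hence $\|e\|\leq\gamma(\varepsilon)\|\omega a(x)\|$, where $\gamma(\varepsilon)\to0$ as $\varepsilon\to0$ and $\gamma$ does not depend on $x$ or $m$. Applying (i) to $y$, we get
\[
\|\omega a(x)\|\leq\|a(y)\|+\|e\|\leq M\|b(y)\|+\|e\|\leq M\|\omega b(x)\|+(M+1)\|e\|.
\]
Choose $\varepsilon$ with $(M+1)\gamma(\varepsilon)\leq1/2$. The left-hand side is finite, so
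\[
a_m(x)\leq2M\|\omega b(x)\|\leq C\sup_k2^{-\varepsilon|k-m|/2}\,b_k(x).
\]
Since $K(t,x;N)$ is monotone in $t$, this gives (ii) with exponent $\varepsilon/2$.
\end{proof}

\begin{remark}
The proof of (i)$\Leftrightarrow$(ii) uses no inner product, and $\ell_2$ can be replaced in it with $\ell_q$, $1\leq q<\infty$. So, for closed subspaces $N_j\subseteq X_j$ of an arbitrary Banach couple, the real interpolation space $(N_0,N_1)_{\theta,q}$ is closed in $(X_0,X_1)_{\theta,q}$ if and only if (ii) holds.
\end{remark}

For Sobolev spaces we obtain the following answers to the questions raised in \cite{CHM}.

\begin{theorem}\label{thCHM}
Let $\Omega\subseteq\R^n$ be a nonempty open set.
\begin{enumerate}
\item[(i)] Let $I$ be an open interval. The spaces $H^{(s)}(\Omega)$, $s\in I$, form an interpolation scale if and only if one linear extension operator is bounded on all of them.
\item[(ii)] Let $s_0<s_1$, $0<\theta<1$, and $s:=s_0+\theta(s_1-s_0)$. Then
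\[
[H^{(s_0)}(\Omega),H^{(s_1)}(\Omega)]_\theta=H^{(s)}(\Omega)
\]
holds with equality of norms if and only if no nonzero element of $H^{(s_0)}(\R^n)$ vanishes on $\Omega$.
\end{enumerate}
\end{theorem}

If $\Omega\neq\R^n$ and $s_0<-n/2$, then a Dirac measure violates the condition in (ii). So the Sobolev scale over a proper open subset is never exact, as conjectured in \cite{CHM}.

\begin{proof}
For (i), apply Theorem~\ref{thScale}(i) to the restriction operator $R$. The converse is the retraction principle.

For (ii), let $X$ and $Y$ be the Sobolev couples over $\R^n$ and $\Omega$, and let $Z$ be the kernel of $R$ in $X_0$. If $Z=\{0\}$, then $R$ is an isometric isomorphism at all orders in $[s_0,s_1]$, and the norms are equal.

Conversely, suppose that they are equal. Let $f\in C_0^\infty(\Omega)$ and $x:=(1-\Delta)^{-s}f$. In $H^{(s)}(\R^n)$ the function $x$ is orthogonal to the kernel of $R$. Hence $\|Rx\|_{Y_\theta}=\|x\|_{X_\theta}$. Since $K(t,Rx;Y)\leq K(t,x;X)$, formula \eqref{eqTheta} shows that these two continuous functions of $t$ coincide. Letting $t\to\infty$ in \eqref{eqK}, we get $\|Rx\|_{Y_0}=\|x\|_{X_0}$. Thus $x$ is orthogonal to $Z$ in $X_0$.

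As $f$ is arbitrary, $Z$ is invariant under the bounded self-adjoint operator $B:=(1-\Delta)^{s_0-s}$. The operator $e^\Delta$ is a continuous function of $B$ and hence a norm limit of polynomials in $B$. So $e^\Delta z\in Z$ for each $z\in Z$. The function $e^\Delta z$ is real analytic on $\R^n$ and vanishes on $\Omega$. Therefore it is zero, and $z=0$.
\end{proof}

\section{Examples}\label{sec6}

The first two examples apply our results. The other two show what cannot be expected in general.

\begin{example}
We describe the open sets $\Omega\subseteq\R^n$ for which the conditions of Theorem~\ref{thSob} hold with $s_0=0$ and $s_1=1$. Let $\mathcal Q_r$ be the standard grid of cubes of side $r$. Let $kQ$ be the open cube concentric with $Q$ and $k$ times larger, and let $v_Q$ be the mean of $v$ over $Q$. Define the capacity $\operatorname{cap}(Q)$ as the minimum of $\|\nabla w\|_{L_2}^2$ over $w\in H^1_0(3Q)$ with $w=1$ a.e.\ on $\Omega\cap2Q$. We claim that the conditions hold if and only if
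\begin{equation}\label{eqCap}
\sum_{Q\in\mathcal Q_r}\operatorname{cap}(Q)\,|v_Q|^2\leq C\bigl(\|v\|_{H^{(1)}(\R^n)}^2+r^{-2}\|v\|_{L_2(\Omega)}^2\bigr)
\end{equation}
with $C$ independent of $v\in H^{(1)}(\R^n)$ and $r\in(0,1]$.

Assume \eqref{eqCap}, and let $v$ be the extension of least norm of $u\in H^{(1)}(\Omega)$. Let $w_Q$ be the minimizers. Take a partition of unity $\eta_Q\in C_0^\infty(2Q)$ with $0\leq\eta_Q\leq1$ and $|\nabla\eta_Q|\leq C/r$. The function
\[
U:=\sum_{Q\in\mathcal Q_r}\eta_Q\,(v-v_Q+v_Qw_Q)
\]
equals $u$ on $\Omega$. The Poincar\'e inequalities on $2Q$ and in $H_0^1(3Q)$ give
\[
r^{-2}\|U\|_{L_2}^2+\|\nabla U\|_{L_2}^2\leq C\|\nabla v\|_{L_2}^2+C\sum_Q\operatorname{cap}(Q)|v_Q|^2.
\]
Hence $J(r,U)\leq CJ(r,u)$. For $r>1$ the same inequality holds with $U=v$. This extension depends on $r$, but Theorem~\ref{thQuot} supplies a single extension operator.

Conversely, let $S$ be a common extension operator, and put $U:=S(v|_\Omega)$. Take $\eta\in C_0^\infty(3Q)$ with $\eta=1$ on $2Q$, $0\leq\eta\leq1$, and $|\nabla\eta|\leq C/r$. The function $\eta\,(v_Q-v+U)$ equals $v_Q$ on $\Omega\cap2Q$. Therefore
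\[
\operatorname{cap}(Q)|v_Q|^2\leq C\int_{3Q}\bigl(|\nabla v|^2+|\nabla U|^2+r^{-2}|U|^2\bigr)\,dx,
\]
and summation yields \eqref{eqCap}.

For a connected open set $\Omega\subseteq\R^2$, condition \eqref{eqCap} is equivalent to the existence of $c>0$ such that
\begin{equation}\label{eqDens}
|\Omega\cap B(x,r)|\geq c\,r^2\quad\text{for all}\quad x\in\Omega,\ 0<r\leq1.
\end{equation}
(Extension operators for such sets are known; see \cite{Shvartsman}.) Indeed, \eqref{eqDens} gives $|\Omega\cap3Q|\geq c\,r^2/4$ whenever $\operatorname{cap}(Q)>0$. Since $\operatorname{cap}(Q)\leq C$, the Poincar\'e inequality on $3Q$ then gives \eqref{eqCap}.

Conversely, let $x\in\Omega\cap Q$, with $r$ so small that $\Omega$ fits in no square of side $2r$. By connectedness, the projection of $\Omega\cap2Q$ on one of the axes has length at least $r/2$. Integrating along the perpendicular segments of $3Q$, we find $\operatorname{cap}(Q)\geq1/6$. Let $v$ equal $1$ on $B(x,2r)$, vanish outside $B(x,2Lr)$, and be harmonic in between. Then \eqref{eqCap} gives
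\[
1/6\leq C\bigl(2\pi/\log L+4\pi L^2r^2+r^{-2}|\Omega\cap B(x,2Lr)|\bigr).
\]
Fixing a large $L$, we obtain \eqref{eqDens} for small radii and hence for all $r\leq1$.
\end{example}

\begin{example}
Let $\Omega\subset\mathbb C^n$, $n\geq2$, be a bounded pseudoconvex domain with $C^\infty$ boundary. Let $W_q^s$ be the space of $(0,q)$-forms with coefficients in $H^{(s)}(\Omega)$, and let $Z_q^s$ be its subspace of $\overline\partial$-closed forms. We claim that there are
\begin{enumerate}
\item[(a)] for $0\leq q\leq n$, a single projection $\Pi_q$ of $W_q^s$ onto $Z_q^s$ that is bounded for all $s\geq0$;
\item[(b)] for $1\leq q\leq n$, a single linear operator $S:Z_q^s\to W_{q-1}^s$ with $\overline\partial S=\Id$ that is bounded for all $s\geq0$.
\end{enumerate}
The Bergman projection cannot in general serve as $\Pi_0$ \cite{Barrett}.

We use J.~J.~Kohn's weighted theory \cite{Kohn}, \cite[Sec.~6.1]{CS}. For each integer $m\geq1$ it provides a projection onto $Z_q^0$ and, if $q\geq1$, a solution operator $S^{(m)}:Z_q^0\to W_{q-1}^0$, both bounded at orders $0$ and $m$. These operators depend on $m$.

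The spaces $W_q^s$ form an interpolation scale over $[0,\infty)$. By the retraction principle so do the spaces $Z_q^s$. Their embedding in $W_q^s$ has a left inverse over every $[0,m]$, and Theorem~\ref{thScale}(ii) gives (a). Any two operators $S^{(m)}$ differ by a mapping into $Z_{q-1}^0$. Hence
\[
S:=(\Id-\Pi_{q-1})\,S^{(m)}
\]
does not depend on $m$, and it satisfies (b).
\end{example}

In the remaining examples $X_\theta$, $0\leq\theta\leq1$, is the Hardy space of $\ell_2$-valued functions $\sum_{k\geq0}x_kz^k$ on the disc $|z|<2^\theta$, with the squared norm $\sum_k4^{k\theta}\|x_k\|^2$. Let $\Phi$ be a bounded holomorphic operator function on the disc $|z|<2$. Suppose that multiplication by $\Phi$ is bounded below on $X_0$ and $X_1$. Then $N:=[\Phi X_0,\Phi X_1]$ is a subcouple, and $N_\theta=\Phi X_\theta$. This space is closed in $X_\theta$ exactly when the multiplication is bounded below on $X_\theta$.

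\begin{example}
Every nonempty compact set $C\subset(0,1)$ is the set of exceptional parameters in Theorem~\ref{thLM} for some subcouple. Indeed, take a sequence $(\theta_k)$ dense in $C$ and put $\Phi(z):=\operatorname{diag}(z-2^{\theta_k})$. The lower bound of the multiplication on $X_\theta$ is $\inf_k|2^\theta-2^{\theta_k}|$. It vanishes if and only if $\theta\in C$.
\end{example}

\begin{example}\label{exTreil}
We construct an uncomplemented subcouple $N$ for which the norms of $N_\theta$ and $X_\theta$ are equivalent on $N_\theta$, uniformly in $\theta\in[0,1]$. S.~Treil's counterexample to the operator corona problem \cite{Treil} gives a bounded holomorphic function $\Phi$ on $|z|<2$ that satisfies $\|\Phi(z)e\|\geq\|e\|$ for all $z$ and $e\in\ell_2$, but has no bounded holomorphic left inverse. For this $\Phi$,
\[
\|\Phi x\|_{X_\theta}\leq\|\Phi x\|_{N_\theta}\leq\|\Phi\|_\infty\|x\|_{X_\theta}\leq\|\Phi\|_\infty\|\Phi x\|_{X_\theta}.
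\]

Suppose that $N$ is complemented. Then multiplication by $\Phi=\sum_l\Phi_lz^l$ has a left inverse $L:X\to X$. Let $(L_{ik})$ be its block matrix in the powers of $z$. Let $G_m$ be a Banach limit of $L_{k+m,k}$ as $k\to\infty$, taken in the weak operator sense. By shift invariance, the matrix $(G_{i-k})_{i,k\in\mathbb Z}$ has norm at most $\|L\|$ for each weight $2^{k\theta}$, $0\leq\theta\leq1$. Hence $G(z):=\sum_mG_mz^m$ is holomorphic and bounded for $1<|z|<2$. In the identity $\sum_lL_{k+m,k+l}\Phi_l=\delta_{m0}\,\Id$ the terms are $O(2^{-l})$ uniformly in $k$. Passing to the Banach limit, we obtain $G\Phi=\Id$.

By Proposition~\ref{prAllan} there is an operator polynomial $P$ such that $D:=\Id-P\Phi$ has norm at most $1/2$ for $|z|\leq3/2$. For each $k\geq1$ the function
\[
(\Id+D+\dots+D^{k-1})P+D^kG
\]
is a bounded left inverse of $\Phi$ on the annulus. Cauchy's formula on $|z|=3/2$ shows that the principal part of its Laurent series is $O(2^{-k})$ for $|z|\geq7/4$. Remove this part. For large $k$ we get a bounded holomorphic function $\widetilde G$ on $|z|<2$ with $\|\widetilde G\Phi-\Id\|\leq1/2$ for $|z|\geq7/4$. By the maximum principle this bound holds on the whole disc. Then $(\widetilde G\Phi)^{-1}\widetilde G$ is a bounded holomorphic left inverse of $\Phi$, a contradiction.

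Thus, by Theorem~\ref{thSub}, some space $N_\psi$ is not closed in $X_\psi$, although no power parameter reveals this.
\end{example}

\end{document}
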